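\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,parskip,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\fix}{fix}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Optimal diameter of random Cayley graphs]{Sparse Random Cayley Graphs of Finite Simple Groups Have Optimal Diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Cayley graph with $k$ generators on a group of order $N$ has diameter at least $\log N/\log(2k+1)$. We show that random generators of finite simple groups attain this bound asymptotically. For groups of Lie type, of any rank and over any field, the diameter is $(1+o(1))\log N/\log k$ with high probability whenever $k\to\infty$, however slowly, and $k=N^{o(1)}$. For the alternating and symmetric groups of degree $n$ the same holds once $k\ge 50\log\log n$.

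Consequently, the threshold for a random Cayley graph of a simple group of Lie type to have diameter at most $d$ lies at edge density $N^{-1+(1+o(1))/d}$, for all growing $d=o(\log N)$. The main new ingredient is an entropy inequality obtained by perturbing one generator at several scales.
\end{abstract}

\maketitle

\section{Introduction}

For a finite group $G$ of order $N$ and a set $S\subseteq G$, the Cayley graph $\Gamma(G;S)$ is the graph on $G$ in which $g$ is joined to $gs$ for every $s\in S$. There are two standard ways to choose $S$ at random. In the model $\mathcal G(G,p)$, each element is put in $S$ independently with probability $p$. In the model $\mathcal G_k(G)$, the set $S$ consists of $k$ independent uniformly random elements, which we call the generators. Counting words of a given length shows that every $\Gamma\in\mathcal G_k(G)$ satisfies
\begin{equation}\label{moore}
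\diam\Gamma\ge\frac{\log N}{\log(2k+1)}.
\end{equation}
Random regular graphs asymptotically attain the corresponding counting bound, by a theorem of Bollob\'as and Fernandez de la Vega~\cite{BF}. We ask when random Cayley graphs do so.

For dense graphs, the group makes little difference. Christofides, Markstr\"om and Savvidou~\cite{CMS}, extending~\cite{CM2}, proved that the threshold for diameter $d$ in $\mathcal G(G,p)$ is reached when $(pN)^d/(N\log N)$ lies between $2^{-d}$ and $d!$. Their result holds for every group and for $d$ up to about $\sqrt{\log N/(2\log\log N)}$; see~\cite{Zhi} for further work on abelian groups of odd order. Similarly, \eqref{moore} is asymptotically sharp for every group if $k=N^{o(1)}$ exceeds every power of $\log N$; see~\cite{AR,Roi}. Zhu~\cite{Zhu} recently proved cutoff for the random walk on every group, starting from $k$ of order $\log N$.

Below $\log N$ generators, everything depends on the group. For abelian groups, balls are so small that the diameter is much larger than $\log N$ when $k=o(\log N)$; precise results are in~\cite{HO}. Simple groups are expected to behave like random regular graphs instead. For instance, Sardari~\cite{Sar} conjectured that random $6$-regular Cayley graphs of $\mathrm{PSL}_2(\mathbb Z/q\mathbb Z)$ have diameter $(1+o(1))\log_5N$; see also~\cite{RS}.

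The published bounds for simple groups are some way from this picture. In bounded rank, two random elements give an expander, by Bourgain and Gamburd~\cite{BG} and Breuillard, Green, Guralnick and Tao~\cite{BGGT}; see~\cite{Sab} for an extension. This yields diameter $O(\log N)$ with a constant depending on the rank. For classical groups of large dimension $n$ over $\mathbb F_q$, Eberhard and Jezernik~\cite{EJ} obtained diameter $q^2n^{O(1)}$ from $q^{O(1)}$ random generators. For two random permutations of $n$ points, Helfgott, Seress and Zuk~\cite{HSZ} obtained $n^2(\log n)^{O(1)}$, which is roughly the square of $\log N$.

We determine the diameter asymptotically, uniformly in the rank and the field. All asymptotic statements refer to an arbitrary sequence of groups with $N\to\infty$, along which $k$, $p$ and $d$ may vary. An event holds with high probability if its probability tends to $1$.

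\begin{theorem}\label{T:Lie}
Let $G$ be a finite simple group of Lie type, of order $N$. Suppose that $k\to\infty$ and $\log k=o(\log N)$. Then with high probability $\Gamma\in\mathcal G_k(G)$ satisfies
\[\diam\Gamma=(1+o(1))\frac{\log N}{\log k}.\]
\end{theorem}

Since $k$ may grow arbitrarily slowly, this is also a statement about bounded degree. For every $\eps>0$ and every fixed $k\ge k_0(\eps)$, all sufficiently large simple groups of Lie type have $\diam\Gamma\le(1+\eps)\log N/\log k$ with probability at least $1-\eps$.

For permutation groups we need $k$ to be at least of order $\log\log\log N$.

\begin{theorem}\label{T:Alt}
Let $G$ be $A_n$ or $S_n$, of order $N$. Suppose that $k\ge50\log\log n$ and $\log k=o(\log N)$. Then with high probability $\Gamma\in\mathcal G_k(G)$ satisfies
\[\diam\Gamma=(1+o(1))\frac{\log N}{\log k}.\]
\end{theorem}

The words we construct use no inverses, so both theorems also hold for directed Cayley graphs. They give the following thresholds.

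\begin{theorem}\label{T:Threshold}
Fix $0<\eps<1$ and let $G$ be a non-abelian finite simple group of order $N$. Suppose that $d\to\infty$ and $d=o(\log N)$. If $G$ is alternating, suppose also that $d\le\log N/\log\log\log\log N$. Then with high probability $\Gamma\in\mathcal G(G,p)$ has diameter at most $d$ if $p\ge N^{-1+(1+\eps)/d}$, and diameter greater than $d$ if $p\le N^{-1+(1-\eps)/d}$.
\end{theorem}

For small $d$ this is less precise than~\cite{CMS}. Its interest lies in the range between $\log N/\log\log N$ and $\log N$, where the same statement is false for abelian groups. We do not obtain the exact constant for a fixed $k$, as Sardari's conjecture requires, and we do not remove the lower bound on $k$ from Theorem~\ref{T:Alt}.

Here is the idea of the proof. Suppose that we can find $N^c$ elements, pairwise far apart in the rank metric, which are words of almost the least possible length $c\log N/\log k$. Character bounds then show that boundedly many random translates of this set multiply to give the whole group, with almost no waste. In bounded rank such a set is supplied by the girth. In large rank it is not: the required words have length of order $n^2$ or more, while the usual method of following one vector through a word stops working at length about $n$.

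To pass this barrier we consider products $a_1ha_2h\cdots a_mh$, where $h$ is one of the random generators and the $a_i$ are shorter words in the others. If $h$ is replaced by $\sigma h$, with $\sigma$ close to the identity, then the product moves only slightly and its distribution does not change. Yet the two products together almost determine $a_1,\ldots,a_m$. It follows that if a typical product has $M$ others near it at one scale, then it has about $M^2$ at the next scale. This can only happen at many consecutive scales if $M$ is negligible to begin with. The use of two evaluations to determine a word is in the spirit of Bourgain's slicing argument for Kakeya sets~\cite{Bou}, and comparing entropies across scales is familiar from work such as~\cite{Hoc}.

Section~2 lists the results that we quote, with two routine consequences. Section~3 contains the parts of the argument which are common to all the groups. Theorem~\ref{T:Lie} is proved in Section~4, and Theorems~\ref{T:Alt} and~\ref{T:Threshold} in Section~5.

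\section{Main Tools}

Logarithms are natural unless a base is shown. The letter $\rho$ always denotes a non-trivial irreducible unitary representation, with degree $d_\rho$ and character $\chi_\rho$.

\subsection{Probabilistic Tools}

We use the basic properties of the Shannon entropy $H$, and the Caro--Wei bound, which says that every graph has an independent set of size at least $\sum_v1/(\deg v+1)$. Both can be found in~\cite{AS}. The following form of the Alon--Roichman theorem~\cite{AR,CM1} is the matrix Hoeffding inequality~\cite{Tro} combined with a union bound.

\begin{theorem}\label{AR}
There is an absolute constant $C$ such that, for independent uniform $g_1,\ldots,g_k\in G$, with high probability $\|\frac1k\sum_i\rho(g_i)\|\le C\sqrt{\log N/k}$ for every $\rho$.
\end{theorem}

\subsection{Group Theoretic Tools}

By a \emph{classical group} we mean one of $\mathrm{SL}_n(q)$, $\mathrm{SU}_n(q)$, $\mathrm{Sp}_n(q)$ and $\Omega^{(\pm)}_n(q)$, with $n$ large, and with $q$ odd for orthogonal groups of odd dimension. It acts on $F^n$, where $Q=|F|$ is $q^2$ in the unitary case and $q$ otherwise. Thus $Q^{n^2/3}\le N\le Q^{n^2}$. We put
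\[\dist(x,y)=\min_{\lambda\in F^*}\rank(x-\lambda y).\]
On $A_n$, we let $\dist(x,y)$ be the number of points at which $x$ and $y$ differ. Both are pseudometrics invariant under left and right multiplication. A set is \emph{$r$-separated} if distinct elements of it are at distance at least $r$.

\begin{theorem}[Liebeck and Shalev~\cite{LS1,LS2}]\label{zeta}
For finite quasisimple groups, $\sum_\rho d_\rho^{-2}\to0$ as $N\to\infty$. In particular, $\min_\rho d_\rho\to\infty$.
\end{theorem}

Parts (a) and (b) of the next theorem are cases of the main result of Larsen and Tiep~\cite{LT}. Their notion of support allows eigenvalues outside $F$, but the eigenspace of such an eigenvalue has dimension at most $n/2$. Part (c) is due to M\"uller and Schlage-Puchta~\cite{MS}; see also~\cite{LaS}.

\begin{theorem}\label{char}
There is an absolute constant $0<\gamma<1$ such that the following hold for every irreducible character $\chi$ of the group in question.
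\begin{itemize}
\item[(a)] If $g$ lies in a classical group and $\dist(g,1)\ge\beta n$, where $\beta\le1/2$, then $|\chi(g)|\le\chi(1)^{1-\gamma\beta}$.
\item[(b)] If $g\ne1$ lies in a simple group of Lie type, then $|\chi(g)|\le\chi(1)^{1-\kappa}$, where $\kappa>0$ depends only on the rank.
\item[(c)] If $n$ is large and $g\in S_n$ has at most $f$ fixed points, where $1\le f\le n$, then $|\chi(g)|\le\chi(1)^{1-\gamma\log(n/f)/\log n}$.
\end{itemize}
\end{theorem}

\begin{lemma}\label{witt}
Let $G$ be a classical group and let $u_1,\ldots,u_j,u$ be linearly independent, where $0\le j\le n/10$. The orbit of $u$ under the pointwise stabilizer of $u_1,\ldots,u_j$ has size at least $Q^{n-j-2}$. The same holds in the dual space.
\end{lemma}

\begin{proof}
This is clear for $\mathrm{SL}_n(q)$. Otherwise, by Witt's lemma, the orbit consists of all vectors outside $\langle u_1,\ldots,u_j\rangle$ which have the same norm as $u$ and the same inner products with the $u_i$. Here the determinant, spinor norm or Dickson invariant of an isometry can be corrected on a non-degenerate subspace orthogonal to all the given vectors. The inner products define an affine space of dimension $n-j$, on whose direction the form has rank at least $n-2j$. So the norm condition holds for a proportion at least $(1-o(1))/Q$ of this space. We then discard at most $Q^j$ vectors. The dual action differs from the natural one by an automorphism of $G$.
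\end{proof}

The next lemma is the usual girth argument, as in~\cite{GHSSV,BGGT}.

\begin{lemma}\label{SZ}
Let $w$ be a non-trivial reduced word of length $\ell$, evaluated at independent uniform elements of a sufficiently large group $G$.
\begin{itemize}
\item[(a)] If $G$ is simple of Lie type and bounded rank, and $\ell\le\log N$, then $\Pr(w=1)\le N^{-c}$, where $c>0$ depends only on the bound on the rank.
\item[(b)] If $G$ is classical, $\log Q\ge n^3$ and $\ell\le\log Q$, then $\Pr(\dist(w,1)<n/8)\le Q^{-1/3}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathbf G$ be the connected algebraic group associated with $G$. Over an algebraically closed field $\mathrm{PSL}_2$ satisfies no law, so $w$ takes a non-central value on $\mathrm{SL}_2$, and hence on $\mathbf G$.

(a) Some polynomial of degree $O(\ell)$ in the matrix entries therefore vanishes whenever $w$ is central, without vanishing identically. By the Schwartz--Zippel estimates of~\cite[Section~5]{BGGT}, which include the twisted groups, a polynomial of degree $D$ which is non-zero on $\mathbf G$ vanishes on a proportion $O(DN^{-c'})$ of the linear cover of $G$. Applying this to one variable at a time gives $\Pr(w=1)=O(\ell^2N^{-c'})$.

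(b) The group $\mathbf G$ contains an $\mathrm{SL}_2$ which acts as the sum of $2\lfloor n/4\rfloor$ natural modules and a trivial module. For a non-central $g$ in this subgroup, the map $Y\mapsto gY-Yg$ on $n\times n$ matrices has rank at least $2(2\lfloor n/4\rfloor)^2\ge n^2/4$. If instead $\dist(g,1)<n/8$, this map has rank less than $n^2/4$. So one of its minors gives a polynomial in the arguments of $w$, of degree $D\le n^3\ell$, which vanishes on our event but not identically.

As a variety over $\mathbb F_q$, the group $\mathbf G$ is a component of a set defined by equations of degree at most $n$ in at most $2n^2$ variables. By B\'ezout's theorem, a proper hypersurface section of degree $D$ has at most $Dn^{2n^2}q^{\dim\mathbf G-1}$ rational points. Also $N\ge q^{\dim\mathbf G}/10$. Taking one variable at a time, the probability is at most $10\ell Dn^{2n^2}/q\le Q^{-1/2+o(1)}$.
\end{proof}

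\subsection{Fourier Tools}

For a probability measure $\nu$ on $G$, write $\hat\nu(\rho)=\sum_x\nu(x)\rho(x)$ and
\[\psi_\nu(\rho)=\frac{\|\hat\nu(\rho)\|_{\HS}^2}{d_\rho}=\sum_{x,y}\nu(x)\nu(y)\frac{\chi_\rho(x^{-1}y)}{d_\rho}.\]
Each $\hat\nu(\rho)$ is a contraction, so $\psi_{\nu*\nu'}\le\min\{\psi_\nu,\psi_{\nu'}\}$. If $h$ is uniform in $G$, then Schur's lemma gives $\E\,\rho(h)Y\rho(h)^{-1}=(\tr Y/d_\rho)I$ for every matrix $Y$, and therefore
\begin{equation}\label{schur}
\E\,\psi_{\nu*\delta_h*\nu'}(\rho)=\psi_\nu(\rho)\,\psi_{\nu'}(\rho).
\end{equation}
We write $\nu_B$ for the uniform measure on a set $B$.

\section{Separated sets and probes}

In this section $G$ is quasisimple, $k\to\infty$ and $\log k=o(\log N)$. Fix $0<\eps<1/100$ and put
\[\eta=\eps/14,\qquad J=\lceil\log_2(1/\eta)\rceil.\]
In view of~\eqref{moore}, our task is to show that with high probability
\begin{equation}\label{goal}
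\diam\Gamma\le(1+O(\eps))\frac{\log N}{\log k}.
\end{equation}
The constant in $O(\eps)$ is absolute. Other constants may depend on $\eps$, and on the bound on the rank when there is one.

We call the first $k'=\lfloor k/2\rfloor$ generators \emph{letters}. The others are \emph{spare}, and each is revealed only when it is needed. A set has \emph{cost} $L$ if each of its elements is a product of fewer than $L$ revealed generators. A measure has cost $L$ if its support does. Thus if $\nu$ and $\nu'$ have costs $L$ and $L'$, and $h$ is a generator, then $\nu*\delta_h*\nu'$ has cost $L+L'$.

\begin{lemma}\label{finish}
Suppose that $\nu$ has cost $L$, that $t$ is a bounded positive integer, and that
\[\psi_\nu(\rho)^t\le\max\{N^{-1-\eps},d_\rho^{-8}\}\quad\text{for every }\rho.\]
After revealing $O(1)$ spare generators, with high probability $\diam\Gamma\le tL$.
\end{lemma}

\begin{proof}
Let $\mu=\nu*\delta_{h_1}*\nu*\cdots*\delta_{h_{t-1}}*\nu$, with spare generators $h_i$. It has cost $tL$, and $\E\psi_\mu=\psi_\nu^t$ by~\eqref{schur}. Fourier inversion gives
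\[N\mu(x)=1+\sum_\rho d_\rho\tr\bigl(\hat\mu(\rho)\rho(x)^{-1}\bigr)=1+F_1(x)+F_2(x),\]
where $F_1$ collects the terms with $\psi_\nu(\rho)^t\le d_\rho^{-8}$ and $F_2$ collects the rest. By the Cauchy--Schwarz inequality and Theorem~\ref{zeta},
\[\E\max_x|F_1(x)|\le\sum_{\rho\text{ in }F_1}d_\rho^2\,\E\psi_\mu(\rho)^{1/2}\le\sum_\rho d_\rho^{-2}=o(1).\]
By Parseval's identity,
\[\E\,\frac1N\sum_x|F_2(x)|^2=\sum_{\rho\text{ in }F_2}d_\rho^2\,\psi_\nu(\rho)^t\le N^{-\eps}.\]
So with high probability $|F_2(x)|\ge1/2$ whenever $\mu(x)=0$, and there are at most $N^{1-\eps/2}$ such $x$.

Now reveal $\lceil3/\eps\rceil$ more spare generators $g_i$. For a given $x$, the probability that $\mu(xg_i^{-1})=0$ for all $i$ is at most $N^{-3/2}$. A union bound over $x$ completes the proof.
\end{proof}

This already deals with $k\ge(\log N)^{1/\eps}$. In that case, by Theorem~\ref{AR}, the distribution $\nu$ of a product of $\ell$ randomly chosen letters has $\psi_\nu\le k^{-(1-2\eps)\ell}$. Lemma~\ref{finish}, with $t=1$ and $\ell=\lceil(1+\eps)\log N/((1-2\eps)\log k)\rceil$, gives~\eqref{goal}. Since we may pass to subsequences, we assume from now on that
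\begin{equation}\label{smallk}
k<(\log N)^{1/\eps}.
\end{equation}

\begin{lemma}\label{code}
Let $c>0$ be fixed. Suppose that $B\subseteq G$ has cost $L$ and size $N^b$, where $c\le b\le\eps$, and that
\[|\chi_\rho(x^{-1}y)|\le d_\rho^{1-16b}\]
for every $\rho$ and all distinct $x,y\in B$. After revealing $O(1)$ spare generators, with high probability $\diam\Gamma\le(1+3\eps)L\log N/\log|B|$.
\end{lemma}

\begin{proof}
We have $\psi_{\nu_B}(\rho)\le2\max\{N^{-b},d_\rho^{-16b}\}$. The integer $t=\lceil(1+2\eps)/b\rceil$ is bounded and is at most $(1+3\eps)/b$. As $N$ and $\min_\rho d_\rho$ tend to infinity, the factor $2^t$ is harmless, and Lemma~\ref{finish} applies.
\end{proof}

It remains to construct large separated sets without wasting length. Suppose that $G$ is classical or alternating. Given $A\subseteq G$ and a positive integer $m$, let $W=A^m$ be the set of sequences of $m$ elements of $A$. For $h\in G$ and $w=(a_1,\ldots,a_m)\in W$ put
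\[X_h(w)=a_1ha_2h\cdots a_mh.\]
We record two observations.
\begin{itemize}
\item[(O1)] If $A$ has cost $L$ and $h$ is a generator, then $X_h(W)h^{-1}$ has cost $mL$. Removing the last $h$ in this way does not change any distances.
\item[(O2)] For every $\sigma\in G$ we have $\dist(X_h(w),X_{\sigma h}(w))\le m\dist(\sigma,1)$.
\end{itemize}

Let $0<\theta\le1/3$. A random element $\sigma$ of $G$ is a \emph{$\theta$-probe at scale $R$} if always $m\dist(\sigma,1)\le R$, and if the following holds when $h$ is uniform and independent of $\sigma$. There is a set $W^*\subseteq W$, depending on $h$ and $\sigma$, such that
\begin{itemize}
\item[(P1)] $\E|W^*|\ge(1-\eta)|W|$;
\item[(P2)] for all $x,x'\in G$, at most $|W|^{4\eta}$ sequences $w\in W^*$ satisfy both
\[\dist(X_h(w),x)\le\theta R\quad\text{and}\quad\dist(X_{\sigma h}(w),x')\le\theta R.\]
\end{itemize}
Probes appear only in the analysis, so they need not be short words in the generators.

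\begin{lemma}\label{doubling}
Suppose that $|W|^\eta\ge2$, and that there are $\theta$-probes at scales $R_0,\ldots,R_{J-1}>0$, where $R_{i+1}\ge3R_i/\theta$. If $h$ is uniform in $G$, then with probability at least $1/2$ the set $X_h(W)$ has a $\theta R_0$-separated subset of size at least $|W|^{1-\eps}$.
\end{lemma}

\begin{proof}
For uniform $h\in G$ and $w\in W$, define
\[D_h(w,r)=\{v\in W:\dist(X_h(v),X_h(w))\le r\},\qquad\Phi(r)=\frac{\E\log|D_h(w,r)|}{\log|W|}.\]
The function $\Phi$ is non-decreasing and takes values in $[0,1]$. We claim that a $\theta$-probe $\sigma$ at scale $R$ forces
\begin{equation}\label{double}
2\Phi(\theta R)\le\Phi(3R)+6\eta.
\end{equation}

Put $r=\theta R$. Given $h$, $\sigma$ and a uniform $w$, choose $w_1\in D_h(w,r)$ and $w_2\in D_{\sigma h}(w,r)$ uniformly and independently. All entropies below are conditional on $(h,\sigma)$. Since $\sigma h$ is also uniform,
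\[H(w,w_1,w_2)=(1+2\Phi(r))\log|W|.\]
We now expand the same entropy in the order $w_1,w_2,w$. First, $H(w_1)\le\log|W|$. Next, (O2) gives $w_2\in D_h(w,r+2R)$, and so
\[w_2\in D_h(w_1,2r+2R)\subseteq D_h(w,3R).\]
The middle set is determined by $h$ and $w_1$. Hence $H(w_2\mid w_1)\le\Phi(3R)\log|W|$. Finally, we distinguish whether $w\in W^*$, and apply (P1) and (P2) with $x=X_h(w_1)$ and $x'=X_{\sigma h}(w_2)$. This gives
\[H(w\mid w_1,w_2)\le\log2+\eta\log|W|+4\eta\log|W|\le6\eta\log|W|.\]
Adding the three bounds proves~\eqref{double}.

As $3R_i\le\theta R_{i+1}$, we can apply~\eqref{double} at the $J$ scales in turn, and obtain $\Phi(\theta R_0)\le6\eta+2^{-J}\le7\eta$. By Markov's inequality, for at least half of the $h\in G$ the average of $\log|D_h(w,\theta R_0)|$ over $w$ is at most $\eps\log|W|$. For such an $h$, join two sequences if their images under $X_h$ are at distance at most $\theta R_0$. By the Caro--Wei bound and convexity, this graph has an independent set of size at least
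\[\sum_{w\in W}\frac1{|D_h(w,\theta R_0)|}\ge|W|^{1-\eps}.\qedhere\]
\end{proof}

When using this lemma we try $\lfloor\sqrt k\rfloor$ spare generators in the role of $h$. With high probability one of them works.

\section{Proof of Theorem~\ref{T:Lie}}

After passing to a subsequence, either the rank is bounded, or $G$ is the central quotient of a classical group with $n\to\infty$.

\subsection{Bounded rank}

Take $\kappa$ from Theorem~\ref{char}(b) and $c$ from Lemma~\ref{SZ}(a). Let $c_1=\min\{c/3,\kappa/16,\eps\}$, and let $\ell$ be the largest integer with $(k')^\ell\le N^{c_1}$. Then $\ell\to\infty$. By Lemma~\ref{SZ}(a) and a union bound, with high probability the $(k')^\ell$ products of $\ell$ letters are distinct. They form a set of cost $\ell+1$ and size $N^{c_1-o(1)}$, to which Lemma~\ref{code} applies. This gives~\eqref{goal}.

\subsection{Large rank: a separated set of moderate size}

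We may replace $G$ by its classical cover. Indeed, uniform elements project to uniform elements, projection does not increase the diameter, and $\log N$ changes by a factor $1+o(1)$. Note that~\eqref{smallk} gives $\log k=O(\log n+\log\log Q)$.

Our first step follows a vector through a word, a method which goes back to Broder and Shamir~\cite{BS} and was developed for classical groups in~\cite{EJ}.

\begin{lemma}\label{trajectory}
Fix $0<\beta\le1/8$. Suppose that $A$ is $\beta n$-separated, that $m\le n/20$ and that $|A|^m\le Q^{\beta n/4}$. If $h$ is uniform, then with high probability $\dist(X_h(w),X_h(w'))\ge\beta n/10$ for all distinct $w,w'\in A^m$.
\end{lemma}

\begin{proof}
Fix distinct $w=(a_i)$ and $w'=(a_i')$. Let $e$ and $f$ be the first and last positions at which they differ. By invariance, the distance in question is that between $Y=a_eh\cdots ha_f$ and $Y'=a_e'h\cdots ha_f'$.

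Choose $v\in F^n$ uniformly. Put $u_f=a_fv$ and $u_f'=a_f'v$, and then $u_i=a_ihu_{i+1}$ and $u_i'=a_i'hu_{i+1}'$ for $i=f-1,\ldots,e$. We reveal these vectors in the order $u_f,u_f',u_{f-1},u_{f-1}',\ldots$. The first two are linearly dependent with probability at most $Q^{1-\beta n}$, because $A$ is separated. Suppose that the vectors revealed so far are independent. To find the next one we evaluate $h$ at a vector outside the span of those at which it has already been evaluated. By Lemma~\ref{witt}, the result is uniform on a set of size at least $Q^{n-2m-2}$. So the next vector lies in the span of its predecessors with probability at most $Q^{4m+2-n}\le Q^{-n/2}$.

It follows that $Yv=u_e$ and $Y'v=u_e'$ are dependent with probability at most $Q^{-0.9\beta n}$. On the other hand, if $\dist(Y,Y')<\beta n/10$, then they are dependent for a proportion at least $Q^{-\beta n/10}$ of the vectors $v$. Hence $\Pr(\dist(Y,Y')<\beta n/10)\le Q^{-0.8\beta n}$. There are at most $Q^{\beta n/2}$ pairs $w,w'$.
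\end{proof}

\begin{lemma}\label{seed}
Let $\beta=10^{-5}/8$. Using five spare generators, with high probability we obtain a $\beta n$-separated set $A$, of some cost $L$, such that
\[Q^{\beta n/8}\le|A|\le Q^{\beta n/4}\quad\text{and}\quad\log|A|\ge(1-\eps)L\log k.\]
\end{lemma}

\begin{proof}
We first find an $n/8$-separated set $A_0$, consisting of products of $\ell$ letters.

Suppose that $\log Q<n^3$. Let $\ell=\lceil1/\eps\rceil$, choose $\ell$ disjoint groups of $\lfloor k'/\ell\rfloor$ letters, and form all products whose $i$th factor comes from the $i$th group. There are $n^{O(1)}$ such products. The quotient of two of them contains some letter exactly once, and so is uniform in $G$. At most $Q^{1+n^2/4}$ elements lie within distance $n/8$ of the identity, while $N\ge Q^{n^2/3}$. So with high probability any two of the products are at distance at least $n/8$.

Suppose instead that $\log Q\ge n^3$. Let $\ell$ be the largest integer with $(k')^\ell\le Q^{1/8}$, so that $\ell\to\infty$, and form all products of $\ell$ letters. The same conclusion follows from Lemma~\ref{SZ}(b).

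In both cases $A_0$ has cost $\ell+1$, and
\[\log|A_0|\ge(1-\eps)(\ell+1)\log k,\qquad n^{-3}\log Q\le\log|A_0|=o(n\log Q).\]
Put $\Lambda=\frac14\beta n\log Q$. For $i=0,\ldots,4$, apply Lemma~\ref{trajectory} and (O1) to $A_i$, with a new spare generator and with
\[m=\min\{\lfloor n/20\rfloor,\lfloor\Lambda/\log|A_i|\rfloor\},\]
and call the resulting set $A_{i+1}$. Each step multiplies both the cost and the logarithm of the size by $m$, and divides the separation by $10$. Also $\log|A_i|\le\Lambda$ throughout. Since $\lfloor n/20\rfloor^5n^{-3}\log Q>\Lambda$, the second term attains the minimum at some step, and from then on $\log|A_i|\ge\Lambda/2$. Take $A=A_5$.
\end{proof}

\subsection{Large rank: the probes}

Fix a set $A$ as in Lemma~\ref{seed}.

\begin{lemma}\label{linearprobe}
Let $K\ge4$ be a fixed even integer, and suppose that $m\to\infty$ and $R=mK\le\eta\beta n/24$. For large $n$ there is an $\eta$-probe at scale $R$.
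\end{lemma}

\begin{proof}
There is an element $\sigma_0\in G$ with $\rank(\sigma_0-1)=K$. For instance, let a unipotent element of $\mathrm{SL}_K(F)$ with $K/2$ Jordan blocks of size two act on the sum of a $K$-dimensional space and its dual, both totally singular if there is a form, and trivially on a complement. Let $\sigma$ be a uniformly random conjugate of $\sigma_0$. Let $Z$ be the image of $\sigma-1$, and let $Z'$ be the row space of $(\sigma-1)h$.

Call $(h,\sigma)$ \emph{good} if the maps $a\mapsto az$ and $a\mapsto\phi a$ are injective on $A$ for all non-zero $z\in Z$ and $\phi\in Z'$. Each of $Z$ and $Z'$ is a uniformly random translate of a fixed space, and each orbit of non-zero vectors has size at least $Q^{n-2}$ by Lemma~\ref{witt}. For distinct $a,a'\in A$, the two kernels of $a-a'$ have size at most $Q^{n-\beta n}$. So $(h,\sigma)$ fails to be good with probability at most $2|A|^2Q^{K+2-\beta n}=o(1)$. In that case we put $W^*=\emptyset$.

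Suppose that $(h,\sigma)$ is good, and write $h'=\sigma h$. Changing $h$ to $h'$ one position at a time, we get
\[X_{h'}(w)-X_h(w)=\sum_{j=1}^mp_j(\sigma-1)h\,s_j,\]
where $p_j=a_1h\cdots ha_j$ and $s_j=a_{j+1}h'\cdots a_mh'$, with $s_m=1$. Let $W^*$ consist of those $w$ for which the sum of the row spaces $Z's_1,\ldots,Z's_m$ is direct. The summands above can then be given arbitrary values in their images independently, and so
\begin{equation}\label{image}
\im\bigl(X_{h'}(w)-X_h(w)\bigr)=p_1Z+\cdots+p_mZ\quad\text{for }w\in W^*.
\end{equation}

To check (P1), reveal a uniform $w$ from right to left. The space $\sum_{i>j}Z's_i$ has dimension at most $R$ and depends only on $a_{j+2},\ldots,a_m$. By goodness, at most $Q^{K+R}$ choices of $a_{j+1}$ make $Z's_j$ meet it non-trivially. Thus $\Pr(w\notin W^*)\le mQ^{K+R}/|A|=o(1)$.

To check (P2), fix $x,x'$ and put $r=\eta R$. For each $w$ counted there, we can choose $\lambda,\lambda'\in F^*$ such that $X_{h'}(w)-X_h(w)$ differs from $\lambda'x'-\lambda x$ by a matrix of rank at most $2r$. Define
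\[U_0=\im(\lambda'x'-\lambda x),\qquad U_j=U_{j-1}+p_jZ.\]
Then $\dim U_0\le R+2r$, and~\eqref{image} gives $\dim U_m\le\dim U_0+2r$. Call $j$ \emph{exceptional} if $p_jZ\cap U_{j-1}=0$. Each exceptional index raises the dimension by $K$, so there are at most $2r/K=2\eta m$ of them.

We specify $w$ by giving $\lambda$, $\lambda'$, the set of exceptional indices, and then $a_1,\ldots,a_m$ in order. When we reach $a_j$, the space $U_{j-1}$ is known. If $j$ is not exceptional, then $p_jz\in U_{j-1}$ for some non-zero $z\in Z$. By goodness, the pair $(z,p_jz)$ determines $a_j$. So there are at most
\[Q^{K+R+4r}\le Q^{3R}\le|A|^\eta\]
choices for $a_j$. In total there are at most $Q^22^m|A|^{2\eta m}|A|^{\eta m}\le|W|^{4\eta}$ sequences.
\end{proof}

We can now finish the proof of Theorem~\ref{T:Lie}. Fix an even integer $K_0\ge48/(\gamma\eta)$, put $K_i=K_0\lceil3/\eta\rceil^i$, and let $m=\lfloor\eta\beta n/(24K_J)\rfloor$. Lemma~\ref{linearprobe} provides $\eta$-probes at the scales $mK_0,\ldots,mK_{J-1}$. By Lemma~\ref{doubling} and (O1), with high probability we obtain an $\eta mK_0$-separated set $B$ of cost $mL$ with
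\[(1-\eps)m\log|A|\le\log|B|\le m\log|A|.\]
Write $|B|=N^b$. Since $m$ is proportional to $n$ and $\log|A|$ to $n\log Q$, the number $b$ is bounded away from zero. Also $b\le3m/n\le\eps$, and $16b\le\gamma\eta mK_0/n$. By Theorem~\ref{char}(a), the hypotheses of Lemma~\ref{code} hold. Hence with high probability
\[\diam\Gamma\le\frac{(1+3\eps)mL\log N}{\log|B|}\le\frac{1+3\eps}{(1-\eps)^2}\cdot\frac{\log N}{\log k}.\]
This is~\eqref{goal}, and we have used only $\sqrt k+O(1)$ spare generators. \qed

\section{Proofs of Theorems~\ref{T:Alt} and~\ref{T:Threshold}}

We prove~\eqref{goal} for $G=A_n$ and $k\ge20\log\log n$. This also covers $S_n$ with $k\ge50\log\log n$. Indeed, with high probability at least $2k/5$ of the generators are even and at least one is odd, and given the parities, the even ones are independent and uniform in $A_n$. By~\eqref{smallk} we have $k\le n^{2/\eps}$.

\subsection{A separated set of permutations}

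Fix an integer $s\ge\max\{4/\eps^2,2/\eta\}$. Let $\ell$ be the least integer with $(k')^\ell\ge n^s$, so that $2/\eps\le\ell=O(\log n)$. Let $A$ be the set of products of $\ell$ letters. It has cost $L=\ell+1$.

\begin{lemma}\label{permseed}
With high probability, any two different words of length $\ell$ in the letters agree on at most $\log^4n$ points.
\end{lemma}

\begin{proof}
Their quotient is a non-trivial reduced word $u$ of length at most $2\ell$. As in~\cite{BS}, follow $j=\lceil\log n\rceil$ independent uniform points through $u$, one after another, revealing values of the letters only when needed. At most $j(2\ell+1)$ points are ever seen. While the current trajectory has visited only new points, its next step reveals a new value, because $u$ is reduced. This value is uniform among at least $n/2$ points. So, conditionally on the past, each trajectory meets a previously seen point with probability $O(\log^3n/n)$. This must happen if its starting point is fixed by $u$. Therefore $\E\fix(u)^j\le(C\log^3n)^j$ for some constant $C$, and $\Pr(\fix(u)>\log^4n)\le(C/\log n)^j$. There are only $n^{O(1)}$ pairs of words.
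\end{proof}

We assume this event from now on. In particular $n^s\le|A|\le n^{2s}$ and $\log|A|\ge(1-\eps)L\log k$. Put
\[m=\left\lfloor\frac n{\log^5n}\right\rfloor,\qquad e=4s+3,\qquad\theta=\frac\eta{2e},\qquad\alpha=\frac{\eta^2}{4e}.\]

\begin{lemma}\label{permprobe}
Let $K$ be a positive integer with $R=mKe\le\alpha n$. For large $n$ there is a $\theta$-probe at scale $R$.
\end{lemma}

\begin{proof}
Let $\sigma$ be a uniformly random product of $K$ disjoint $e$-cycles, and let $Z$ be its support. It is even, since $e$ is odd. Call $\sigma$ \emph{good} if the restriction to any one of these cycles is injective on $A$. This fails with probability at most $Kn^{4s}(\log^4n/n)^e=o(1)$, and then we put $W^*=\emptyset$.

With $p_j=a_1h\cdots ha_j$, we have
\begin{equation}\label{lamps}
X_{\sigma h}(w)X_h(w)^{-1}=(p_1\sigma p_1^{-1})(p_2\sigma p_2^{-1})\cdots(p_m\sigma p_m^{-1}).
\end{equation}
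A \emph{clash} is a quadruple $(i,j,z,z')$ with $i\ne j$, $z,z'\in Z$ and $p_iz=p_jz'$. For good $\sigma$, let $W^*$ consist of the sequences with at most $\eta mK$ clashes.

To check (P1), take $w$ uniform. Averaging over $Z$, the expected number of clashes with $z\ne z'$ is at most $m^2|Z|^2/n\le\alpha R$. The expected number with $z=z'$ is $\frac{|Z|}n\sum_{i\ne j}\E\fix(p_i^{-1}p_j)$. Let $M$ be the average of the permutation matrices of the elements of $A$. It is a contraction, and $\|M\|_{\HS}^2\le2\log^4n$ by Lemma~\ref{permseed}. For $i<j$ and fixed $h$ we have $\E\fix(p_i^{-1}p_j)=\tr((hM)^{j-i})$. This is at most $\|M\|_{\HS}^2$ if $j-i\ge2$, and at most $\sqrt n\|M\|_{\HS}$ if $j-i=1$. So the sum over $i\ne j$ is $o(mn)$. The expected number of all clashes is therefore at most $2\alpha R=\eta^2mK/2$, and (P1) follows from Markov's inequality.

To check (P2), fix $x,x'$ and consider a sequence $w$ counted there. The factors in~\eqref{lamps} have $mK$ non-trivial cycles in all. At most $\eta mK$ of these meet another one, and the rest are cycles of the product. The product differs from $x'x^{-1}$ on at most $2\theta R=\eta mK$ points. Hence all but $2\eta mK$ of the $mK$ cycles are cycles of $x'x^{-1}$. So, apart from at most $2\eta m$ exceptional indices, for each $j$ there is an $e$-cycle $\tau$ of $\sigma$ such that $p_j\tau p_j^{-1}$ is a cycle of $x'x^{-1}$.

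For such a $j$, the choice of $\tau$ and of the image under $p_j$ of its least point determines $p_j$ on all of $\tau$. Given $a_1,\ldots,a_{j-1}$, this determines $a_j$, as $\sigma$ is good. Thus there are at most $n^2\le|A|^\eta$ choices for $a_j$, and at most $2^m|A|^{2\eta m}|A|^{\eta m}\le|W|^{4\eta}$ sequences in total.
\end{proof}

Put $K_i=K_0\lceil3/\theta\rceil^i$, where $K_0$ is the largest integer for which $mK_Je\le\alpha n$. Lemmas~\ref{permprobe} and~\ref{doubling} give, with high probability, a $cn$-separated set $B$ of cost $mL$, where $c>0$ is a constant, such that
\begin{equation}\label{Bsize}
\log|B|\ge(1-\eps)^2mL\log k\quad\text{and}\quad\log|B|=\Theta(n/\log^4n).
\end{equation}

\subsection{Proof of Theorem~\ref{T:Alt}}

For elements moving $cn$ points, the saving in Theorem~\ref{char}(c) is weaker than that in Theorem~\ref{char}(a) by a factor of $\log n$. We make up for this by repeated squaring, in which one spare generator serves a whole level, much as in Nisan's generator~\cite{Nis}. This is the only place where the lower bound on $k$ is used.

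Let $\nu_0=\nu_B*\nu_A$, which has cost $(m+1)L$. Each $\rho$ is a summand of the restriction of an irreducible representation of $S_n$ of degree $d_\rho$ or $2d_\rho$, and $d_\rho\ge n-1$. So Theorem~\ref{char}(c) gives
\[\psi_{\nu_B}(\rho)\le\frac2{|B|}+2d_\rho^{-\gamma c/\log n}\quad\text{and}\quad\psi_{\nu_A}(\rho)\le n^{-\gamma/3}.\]
Since $\psi_{\nu_0}$ is at most the minimum of these, and a minimum is at most a geometric mean,
\[\psi_{\nu_0}(\rho)\le u_\rho:=\max\left\{\frac4{|B|},\ n^{-\gamma/7}d_\rho^{-\gamma c/(2\log n)}\right\}.\]

We claim that $\sum_\rho u_\rho^\eps=O(n^{-\gamma\eps/7})$. Say that $\rho$ has level $i\ge1$ if the longest row or column of its Young diagram has length $n-i$. By the standard bound on the partition function, at most $2\exp(3\sqrt i)$ representations have level $i$. By~\cite[Section~2]{LS1}, their degrees are at least $\frac12\binom{n-i}i$ if $i\le n/3$, and are exponentially large in $n$ otherwise. In all cases $\log d_\rho\ge c'i^{2/3}\log n$ for an absolute constant $c'>0$. Thus $\sum_\rho d_\rho^{-\delta/\log n}=O(1)$ for each fixed $\delta>0$. The terms $(4/|B|)^\eps$ are negligible by~\eqref{Bsize}, and the claim follows.

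Define $\nu_{j+1}=\nu_j*\delta_{h_j}*\nu_j$, with a new spare generator $h_j$ at each step. By~\eqref{schur} and Markov's inequality, with probability $1-O(n^{-\gamma\eps/7})$ we have
\[\psi_{\nu_{j+1}}(\rho)\le u_\rho^{-\eps}\,\psi_{\nu_j}(\rho)^2\quad\text{for every }\rho.\]
Stop at the index $j$ for which $\frac\eps2\log N<2^j\log|B|\le\eps\log N$. Then $2^j=\Theta(\log^5n)$, so $j\le8\log\log n$, and with high probability all the steps succeed. At each step, the new value of $u_\rho^{-\eps}\psi(\rho)$ is at most the square of the old one. Consequently
\[\psi_{\nu_j}(\rho)\le u_\rho^{(1-\eps)2^j}\le\max\left\{|B|^{-(1-2\eps)2^j},\,d_\rho^{-8}\right\}.\]
The measure $\nu_j$ has cost $2^j(m+1)L$. We apply Lemma~\ref{finish} with the bounded integer
\[t=\left\lceil\frac{(1+\eps)\log N}{(1-2\eps)2^j\log|B|}\right\rceil\le(1+O(\eps))\frac{\log N}{2^j\log|B|}.\]
Together with~\eqref{Bsize}, this gives~\eqref{goal}. The number of spare generators used is at most $8\log\log n+\sqrt k+O(1)<k/2$. \qed

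\subsection{Proof of Theorem~\ref{T:Threshold}}

Now let $\eps$ be as in the statement of that theorem, and note that $N^{1/d}\to\infty$.

If $pN\le N^{(1-\eps)/d}$, then with high probability $2|S|+1<N^{1/d}$, by Markov's inequality. A ball of radius $d$ then has fewer than $N$ elements.

If $pN\ge N^{(1+\eps)/d}$, then with high probability $|S|\ge k$, where $k=\lceil N^{(1+\eps/2)/d}\rceil$. Given its size, $S$ is a uniformly random set, so it can be coupled to contain $k$ independent uniform elements. We have $k\to\infty$ and $\log k=o(\log N)$. In the alternating case we also have $k\ge(\log\log\log N)^{1+\eps/2}\ge50\log\log n$ for large $n$. By Theorems~\ref{T:Lie} and~\ref{T:Alt} and the classification of finite simple groups, with high probability the diameter is at most $(1+o(1))d/(1+\eps/2)\le d$. \qed

\end{document}
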